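\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]
\newcommand{\mA}{\mathbb{A}}
\newcommand{\mC}{\mathbb{C}}
\newcommand{\mQ}{\mathbb{Q}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\mT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fJ}{\mathfrak{J}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\rU}{\mathrm{U}}
\newcommand{\BC}{\mathrm{BC}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
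\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[A local criterion for Bessel periods]{A local criterion for the non-vanishing of Bessel periods for $\left(\mathrm{U}(2n),\mathrm{U}(1)\right)$ over CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a tempered cuspidal representation of a unitary group attached to an arbitrary CM field, with discrete series at infinity. We show that the condition on the central $L$-value can be deleted from the Gan--Gross--Prasad criterion for $\left(\rU(2n),\rU(1)\right)$, at the cost of a finite order twist which is trivial at any prescribed finite set of places. Each archimedean component of the character of $\rU(1)$ has to avoid a finite set. It follows that every such $\pi$, of any rank, weight and level, has infinitely many twists by characters of $\rU(1)$ with non-zero central value.
\end{abstract}
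\maketitle

\section{Introduction}
According to Gan, Gross and Prasad~\cite{GGP}, a Bessel period can vanish for two reasons: a local model may be missing, or a central $L$-value may be zero. Furusawa and Morimoto~\cite{FM} proved this for $\left(\rU(2n),\rU(1)\right)$ by the theta correspondence. Beuzart-Plessis and Chaudouard~\cite{BPC} proved it for all Bessel periods on unitary groups, together with the Ichino--Ikeda-type formula. These theorems leave open whether, for a given cusp form on $\rU(2n)$, the central value is non-zero for even one character of $\rU(1)$. Jiang and Zhang~\cite{JZ} found such a character for $\rU(N)$ with $N\le 4$, and for larger $N$ under a conjecture on global packets. In this paper we remove the second obstruction for cohomological forms over all CM fields.

\subsection*{Notation}
Throughout, $F$ is a totally real field with adele ring $\mA$, and $E$ is a totally imaginary quadratic extension, with quadratic character $\chi_E$. We fix a non-trivial character $\psi$ of $\mA/F$ and a complex conjugation $c$ in the absolute Galois group $G_F$. We write $g^c=cgc$ for $g\in G_E$. For an $F$-group $H$ we put $[H]=H(F)\backslash H(\mA)$.

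A character of $\mA_E^\times/E^\times\mA^\times$ is called \emph{anticyclotomic}. We regard it as a character of $[\rU(1)]$ through the isomorphism $a\mapsto \bar a/a$. For a finite set $S$ of places of $F$, let $\cX_S$ be the group of anticyclotomic characters of finite order which are trivial on $E_v^\times$ whenever $v\in S$ or $v$ does not split in $E$. Put $\cX=\cX_\emptyset$.

If an automorphic representation of $\GL_N(\mA_E)$ has the parameter $\bigoplus_j(z/\bar z)^{a_j}$ at an archimedean place, we call the $a_j$ its \emph{exponents} at that place.

\subsection{Bessel period}
Let $\mathcal G_n$ be the set of groups $G=\rU(V)$, where the Hermitian space $V$ is the sum of $n-1$ hyperbolic planes and a plane $V_0$. Let $N_G$ be the unipotent radical of the stabilizer of a maximal isotropic flag in $V_0^\perp$. An anisotropic vector $e\in V_0$ determines a generic character $\psi_e$ of $[N_G]$, as in \cite[Section~1.2]{FM}. Let $D_e\simeq\rU(1)$ be the stabilizer of $e$ in $\rU(V_0)$, and put $R_e=D_eN_G$.

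Let $\Lambda$ be an anticyclotomic character. A cuspidal representation $\pi$ of $G(\mA)$ \emph{has the $(e,\psi,\Lambda)$-Bessel period} if
\[
B_{e,\psi,\Lambda}(\varphi)=\int_{[D_e]}\int_{[N_G]}\varphi(ut)\,\psi_e(u)^{-1}\Lambda(t)^{-1}\,du\,dt
\]
is non-zero for some $\varphi\in\pi$. A necessary condition at each place $v$ is
\begin{equation}\label{local}
\Hom_{R_e(F_v)}\left(\pi_v,\Lambda_v\otimes\psi_{e,v}\right)\ne0 .
\end{equation}

\subsection{The Gan--Gross--Prasad conjecture}
Suppose that $\pi$ is tempered. Let $\Pi=\Pi_1\boxplus\dots\boxplus\Pi_t$ be its base change to $\GL_{2n}(\mA_E)$, and put $L(s,\pi\times\Lambda)=L(s,\Pi\otimes\Lambda)$. By \cite[Theorem~1.2]{FM} (see also \cite[Section~1.3]{BPC}), the following hold.
\begin{enumerate}
\item[(I)] $L(\frac12,\pi\times\Lambda)\neq0$ if and only if some tempered cuspidal representation of a group in $\mathcal G_n$, nearly equivalent to $\pi$, has a Bessel period with respect to $\Lambda$.
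\item[(II)] $\pi$ has the $(e,\psi,\Lambda)$-Bessel period if and only if $L(\frac12,\pi\times\Lambda)\neq0$ and \eqref{local} holds for all $v$.
\end{enumerate}

\subsection{Main results}
Suppose also that $\pi_\infty$ is a discrete series representation. Then the exponents of $\Pi\otimes\Lambda$ lie in $\frac12+\mZ$. We say that $\Lambda$ is \emph{separated from} $\pi$ if none of them is $\pm\frac12$. This excludes at most $4n$ characters $\Lambda_v$ at each archimedean place.

\begin{theorem}\label{main}
Let $G\in\mathcal G_n$, and let $\pi$ be an irreducible cuspidal tempered automorphic representation of $G(\mA)$ such that $\pi_\infty$ is a discrete series representation. Let $\Lambda$ be separated from $\pi$. Then the following conditions are equivalent.
\begin{enumerate}
\item[(a)] The condition \eqref{local} holds at every place $v$ which does not split in $E$.
\item[(b)] $\pi$ has the $(e,\psi,\Lambda\chi)$-Bessel period for some $\chi\in\cX$.
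\item[(c)] For every finite set $S$, $\pi$ has the $(e,\psi,\Lambda\chi)$-Bessel period for infinitely many $\chi\in\cX_S$.
\end{enumerate}
\end{theorem}

In contrast to (II), no $L$-value appears. The theorem rests on a non-vanishing result for general linear groups.

\begin{Definition}
A cuspidal automorphic representation $\Sigma$ of $\GL_N(\mA_E)$ is of \emph{separated type} if $\Sigma^c\simeq\Sigma^\vee$ and its exponents at each archimedean place are distinct elements of $\frac12+\mZ$ different from $\pm\frac12$.
\end{Definition}

We write $\epsilon(\Sigma)\in\{\pm1\}$ for the root number. It does not change under twisting by $\cX$.

\begin{theorem}\label{nonvanishing}
Let $\Sigma_1,\dots,\Sigma_t$ be of separated type, of any ranks, with $\epsilon(\Sigma_j)=1$ for all $j$. Then for every finite set $S$ there are infinitely many $\chi\in\cX_S$ such that
\[
\prod_{j=1}^tL\left(\tfrac12,\Sigma_j\otimes\chi\right)\neq0 .
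\]
\end{theorem}

\begin{corollary}\label{existence}
Let $\pi$ be a cuspidal representation of a unitary group in $N\ge1$ variables for $E/F$, with generic $A$-parameter and with discrete series at infinity. Then $L(\frac12,\pi\times\Lambda)\neq0$ for infinitely many characters $\Lambda$ of $\mA_E^\times/E^\times$ with $\Lambda|_{\mA^\times}=\chi_E^N$.
\end{corollary}

This proves the non-vanishing predicted in \cite{JZ} for all such $\pi$. In particular the equivalent conditions in (I) hold for infinitely many $\Lambda$. We also obtain a Hasse principle for the Fourier coefficient attached to $\psi_e$.

\begin{corollary}\label{hasse}
Let $\pi$ be as in Theorem~\ref{main}. Suppose that, at each archimedean place $v$, either $\pi_v$ is generic or the exponents of $\Pi$ differ pairwise by at least $3$. Then $\varphi\mapsto\int_{[N_G]}\varphi(u)\psi_e(u)^{-1}du$ is non-zero on $\pi$ if and only if $\Hom_{N_G(F_v)}(\pi_v,\psi_{e,v})\ne0$ for all $v$.
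\end{corollary}

\begin{Remark}
We expect Theorem~\ref{main} to hold for every quadratic extension of number fields and without conditions at infinity. Our method does not reach this, since it needs Galois representations and a definite unitary group. Like \cite{FM}, we use the endoscopic classification for unitary groups.
\end{Remark}

\begin{Remark}
For an arbitrary cusp form on $\GL_N$, analytic methods produce a character twist with non-zero central value when $N$ is small. See Luo~\cite{Luo} for $N=3$ and Radziwi{\l}{\l} and Yang~\cite{RY} for $N=4$. Those twists need not be conjugate self-dual.
\end{Remark}

\subsection{Method of proof}
We show that the central value is non-zero if two Selmer groups vanish (Theorem~\ref{criterion}), and then we kill these groups by twisting.

Implications of the first kind are due to Bella\"iche and Chenevier~\cite{BC1}, Skinner and Urban~\cite{SU}, Hernandez~\cite{He} and Wan~\cite{Wan}. The first three works concern imaginary quadratic fields. The last one assumes that the representation is ordinary at $p$, and ordinary primes are not known to exist in general. As Wan explains, the difficulty for $F\neq\mQ$ is that the Galois extension one constructs may come from a unit of $F$.

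As in \cite{BC1}, we deform a non-tempered form $\Theta$ on a definite unitary group in $N+2$ variables. The new point is to follow a period of $\Theta$ along the deformation. If $L(\frac12,\Sigma)=0$, this period vanishes on every tempered form whose parameter contains $\Sigma$, but it does not vanish on $\Theta$. Hence $\Sigma$ cannot split off from the deformation, and units play no role. We deform the nebentypus at one auxiliary prime, in the manner of Taylor and Wiles, so that no ordinarity is needed.

The idea of lowering Selmer ranks by twisting is due to Mazur and Rubin~\cite{MR2}. Our version uses a tame height pairing in the spirit of Mazur and Tate~\cite{MT}.

\subsection{Organization of the paper}
Section~\ref{s:setup} collects the results which we quote. In Section~\ref{s:pullback} we construct $\Theta$ and its period. Section~\ref{s:criterion} proves the Selmer group criterion, and Section~\ref{s:twist} treats Selmer groups of twists. We prove Theorem~\ref{nonvanishing} in Section~\ref{s:nonvanishing}, and Theorem~\ref{main} and the corollaries in Section~\ref{s:main}.

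\section{Set up}\label{s:setup}
\subsection{Galois representations}\label{ss:galois}
For a prime $p$ we fix an isomorphism $\overline{\mQ}_p\simeq\mC$. We denote by $L$ a sufficiently large finite extension of $\mQ_p$, with ring of integers $\cO$ and uniformizer $\varpi$. Uniformizers correspond to geometric Frobenius elements, and $L(1)$ has Hodge--Tate weight $-1$. For a Galois representation $U$ we put $U^*=U^\vee(1)$, and $\overline U$ denotes its semisimplified reduction.

Let $\Sigma$ be cuspidal and conjugate self-dual, with distinct exponents in $\frac12+\mZ$ at each archimedean place. Then $\Sigma$ is conjugate symplectic and tempered. There is a semisimple representation $W=W_\Sigma$ of $G_E$ with the following properties (\cite[Theorem~2.1.1]{BLGGT}, \cite{Ca}, \cite{BC2}).
\begin{itemize}
\item At $w\nmid p$, it corresponds to $\Sigma_w\otimes|\det|^{1/2}$ and is pure of weight $-1$.
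\item At $w\mid p$, it is de Rham with weights $-a-\frac12$, where $a$ runs over the exponents. It is crystalline if $\Sigma_w$ is unramified.
\item There is an isomorphism $W^c\simeq W^*$ given by a symmetric bilinear form. We call such an isomorphism a \emph{polarization}.
\end{itemize}
For exponents in $\mZ$ there is a similar representation, corresponding to $\Sigma_w$ itself.

We use the classification of \cite{Mok,KMSW,CZ} in two ways. The first is the multiplicity formula for generic parameters. The second concerns an arbitrary automorphic representation $\tau$ of a totally definite unitary group. It has an $A$-parameter $\boxplus_j\tau_j[d_j]$. The associated isobaric representation $\BC(\tau)$ agrees with $\tau$ at the split places, has the infinitesimal character of $\tau_\infty$, and is unramified wherever $\tau$ is. The Galois representations of the $\tau_j$ then give one for $\tau$.

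\subsection{Good primes}
Let $\Sigma$ be of separated type and of rank $N$. We call $p$ \emph{good} for $\Sigma$ if
\begin{itemize}
\item $E$ and $\Sigma$ are unramified above $p$,
\item $p>2(N+2+|a|)$ for every exponent $a$,
\item $\overline W|_{G_{E(\zeta_p)}}$ is absolutely irreducible.
\end{itemize}
We do not require $p$ to split in $E$.

\begin{lemma}\label{good}
Finitely many representations of separated type have a common good prime.
\end{lemma}
\begin{proof}
Patrikis and Taylor~\cite[Theorem~1.7]{PT} show that $W_\Sigma$ is irreducible for $p$ in a set of positive density. Up to a set of density zero, the set in their proof consists of the primes whose Frobenius in a certain Galois CM field is complex conjugation. Taking a compositum, we see that finitely many such sets meet in a set of positive density. By \cite[Proposition~5.3.2]{BLGGT}, outside a set of density zero the irreducibility of $W_\Sigma$ implies that of $\overline W_\Sigma|_{G_{E(\zeta_p)}}$.
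\end{proof}

Let $p$ be good for $\Sigma$. By a \emph{lift} we mean a polarized lift of $\overline W$ which is unramified almost everywhere and is crystalline above $p$ with the same weights as $W$. Lifts are Fontaine--Laffaille, hence potentially diagonalizable. So the following results apply.
\begin{enumerate}
\item[(L1)] Every lift is of the form $W_{\Sigma'}$ with $\Sigma'$ of separated type \cite[Theorem~4.2.1]{BLGGT}.
\item[(L2)] Let $q\nmid p$ be a finite place of $F$, split or not, and let a polarized local lift of $\overline W$ at $q$ be given. Then there is a lift which has the inertial type of this local lift at $q$, and the inertial type of $W$ at all other places \cite[Corollary~5.1.1]{BG}. Here the inertial type does not record the monodromy operator.
\end{enumerate}

\subsection{Selmer groups}
We write $h(U)=\dim H^1_f(E,U)$ for the dimension of the Bloch--Kato Selmer group \cite{BK}. Let $T\subset U$ be a lattice. Locally, $H^1_f$ for $T$ and for $U/T$ is defined by inverse image and by image. The resulting group $H^1_f(E,U/T)$ is cofinitely generated of corank $h(U)$.

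\begin{lemma}\label{selmer basic}
Let $\Sigma$ be of separated type, and let $U$ be $W$ or $W(-1)$. Then $H^1_f(E_w,U)=H^1(E_w,U)$ for $w\nmid p$, and $h(U)=h(U^*)$.
\end{lemma}
\begin{proof}
The representation $U^*$ is pure of negative weight, so $H^0(E_w,U^*)=0$. This gives the first assertion. Neither $U$ nor $U^*$ has global invariants. By Poitou--Tate duality, $h(U)-h(U^*)$ is therefore the number of negative Hodge--Tate weights of $U$, counted over all embeddings of $E$, minus $N[F:\mQ]$. Since $\frac12$ is not an exponent, in both cases the negative weights correspond to the positive exponents. Conjugate embeddings have opposite exponents, so there are $N[F:\mQ]$ of these.
\end{proof}

We shall use the following consequence of Fontaine--Laffaille theory \cite[Section~4]{BK}.
\begin{enumerate}
\item[(FL)] Let $p$ be good, $w\mid p$, $j\in\{0,1\}$, and let $T\subset W$ be a lattice. An extension of $\cO(j)/\varpi^a$ by $T/\varpi^a$ over $E_w$ is Fontaine--Laffaille if and only if its class comes from $H^1_f(E_w,T(-j))$.
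\end{enumerate}

\subsection{Root numbers and auxiliary characters}\label{ss:root}
We compute local root numbers with a non-trivial character of $\mA_E/(E+\mA)$. For a conjugate symplectic parameter they are signs, with the following properties \cite[Section~5]{GGP}. At a split place of $F$ the sign is $1$. At an archimedean place it is the product of the signs of the exponents, for a suitable identification $E_v\simeq\mC$. At an inert place it is $(-1)^{\mathfrak a}$, where $\mathfrak a$ is the conductor exponent, times a sign depending only on the dimension. The last fact follows by twisting with the unramified quadratic character, since conjugate orthogonal parameters have root number $1$.

Call a finite set $S$ of places of $F$ \emph{large} if it contains the archimedean places and the places ramified in $E$, and the ring $\cO_{E,S}$ of $S$-integers of $E$ is principal.

\begin{lemma}\label{characters}
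\begin{enumerate}
\item Let $S$ be large. Let $\fq\nmid d$ be a prime of $E$ outside $S$ which is split over $F$ and splits completely in $E\bigl(\zeta_d,(\cO_{E,S}^\times)^{1/d}\bigr)$. Then there is a homomorphism $\kappa\colon G_E\to\mZ/d$, unramified outside $\fq\bar\fq$ and surjective on inertia at $\fq$, such that all characters factoring through $\kappa$ lie in $\cX_S$.
\item Let characters of $E_v^\times/F_v^\times$ be given at the non-split places, almost all trivial. They are the components of an anticyclotomic character, which may be taken unramified at any given finite set of split places.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The quotient of $\mA_E^\times/E^\times$ by the groups $E_v^\times$ for $v\in S$ and by the local units away from $\fq$ is $\cO_{E_\fq}^\times/\cO_{E,S}^\times$. It has a continuous surjection $\kappa_0$ onto $\mZ/d$. Put $\kappa(a)=\kappa_0(a/\bar a)$.

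(2) Take the product of the groups $\rU(1)(F_v)$ at the non-split places and of the maximal compact subgroups at the given split places. It is compact and injects into $[\rU(1)]$, so its characters extend.
\end{proof}

\subsection{Two auxiliary conditions}
Let $p$ be good for $\Sigma$, and let $r_v$ be the number of positive exponents at $v\mid\infty$. The following conditions will be arranged later by twisting and base change.
\begin{enumerate}
\item[(R)] There are a place $w_0\nmid 2p$ of $E$, split over a place $v_0$ of $F$, and a character $\chi_0$ of $E_{w_0}^\times$ of order $4$ on the units, such that $\Sigma_{w_0}\otimes\chi_0^{-1}$ has a non-zero Iwahori-fixed vector.
\item[(D)] Either $N$ and $\sum_{v\mid\infty}(r_v-N/2)$ are both even, or the parameter of $\Sigma$ at some non-split finite place prime to $p$ has an irreducible conjugate symplectic summand of odd multiplicity.
\end{enumerate}
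The second alternative in (D) always holds when $N$ is odd.

Fix $\ii\in\cO$ with $\ii^2=-1$. Under (R), we fix an element $g_0$ of a pro-$2$ subgroup of the inertia group at $w_0$ which acts on $W$ by the scalar $\ii$. Then $g_0$ acts trivially on $L(1)$, and $g_0^c$ acts on $W$ by $-\ii$.

\section{Pull-back computation on a definite unitary group}\label{s:pullback}
In this section and the next, $\Sigma$ is of separated type and of rank $N$, the prime $p$ is good, and (R) and (D) hold. Put $m=N+2$. Fix a Hecke character $\mu$ of $E$ with $\mu|_{\mA^\times}=\chi_E^N$, unramified above $p$ and $v_0$. Theta lifts are taken with respect to the splitting characters $(\mu,\mu)$ and an additive character unramified above $p$, with the conventions of \cite{AG}.

\subsection{A non-tempered representation}
\begin{lemma}\label{theta}
There are a skew-Hermitian space $X$ of dimension $N$, a totally definite Hermitian space $Y$ of dimension $m$, a cuspidal representation $\pi_X$ of $\rU(X)(\mA)$, and an irreducible constituent $\Theta$ of its theta lift to $\rU(Y)(\mA)$, such that:
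\begin{enumerate}
\item $\rU(Y)$ and $\Theta$ are unramified above $p$;
\item at each split place $v=w\bar w$, the representation $\Theta_v\otimes\mu_w^{-1}$ of $\GL_m(E_w)$ is the induced representation $\Sigma_w\times\mathbf 1_{\GL_2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $v\mid\infty$. The exponents of $\Sigma$ together with $\pm\frac12$ are distinct. After the twist by $\mu_v$, they form the infinitesimal character of a representation of the compact group $\rU(m)$. By Kashiwara and Vergne~\cite{KV}, this representation corresponds to a holomorphic or antiholomorphic discrete series $\pi_{X,v}$ of $\rU(r_v,N-r_v)$ with parameter $\Sigma_v\otimes\mu_v$.

By (D), there is a space $X$ with these signatures, with a self-dual lattice above $p$, and such that all local packets of $\Sigma\otimes\mu$ on $\rU(X)$ are non-empty. Indeed, in the first case we take $X$ split at all finite places. In the second case the packet at the distinguished place meets both pure inner forms, and we adjust the discriminant there. The parameter is cuspidal, so every member of the global packet on $\rU(X)$ is automorphic. Take a member $\pi_X$ with the above components at infinity and unramified above $p$. It is cuspidal since it is tempered.

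Let $v$ be finite and non-split. By the conservation relation, $\pi_{X,v}$ has a non-zero lift to at least one Hermitian space $Y_v$ of dimension $m$. When all data are unramified, in particular above $p$, we take the space with a self-dual lattice, and then the lift is unramified. At an inert place where all data are unramified, the tempered representation $\pi_{X,v}$ does not occur in dimension less than $N$, so both spaces of dimension $m$ may be used \cite[Theorem~4.1]{AG}. Adjusting the discriminant at one such place prime to $p$, we obtain a totally definite $Y$ for which all local lifts are non-zero.

Since $Y$ is anisotropic, the Siegel--Weil formula of \cite{Ich} applies. The Rallis inner product formula expresses the norm of the global lift, up to a non-zero constant, as a partial $L$-value of $\Sigma$ at $\frac32$ times finitely many convergent local integrals. The $L$-value is a convergent Euler product. The local integrals are not identically zero, by \cite[Proposition~11.6]{GQT} at the finite places and by \cite{Li} at infinity. Hence the global lift is non-zero. Assertion (2) follows from \cite{Mi}.
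\end{proof}

\subsection{Restriction to a hyperplane}
Put $\mathbf G=\rU(Y)$. Fix a non-zero $y_0\in Y$, and put $Y_1=y_0^\perp$ and $H=\rU(Y_1)$. Let $\mathcal N$ be the space of automorphic forms on $H(\mA)$ all of whose theta lifts to $\rU(X)$ vanish. The splitting over $H$ is again given by $\mu$.

\begin{proposition}\label{pullback}
\begin{enumerate}
\item For every $\varphi\in\Theta$, the restriction $\varphi|_{H(\mA)}$ is orthogonal to $\mathcal N$.
\item Let $\tau$ be an automorphic representation of $\mathbf G(\mA)$ with generic parameter, such that $L(\frac12,\BC(\tau)\otimes\mu^{-1})=0$. Then $\varphi|_{H(\mA)}\in\mathcal N$ for every $\varphi\in\tau$.
\end{enumerate}
\end{proposition}
\begin{proof}
On $\rU(X)\times H$, a theta kernel for $(X,Y)$ is a finite sum of products
\begin{equation}\label{seesaw}
\theta_{X,Y_1}(x,h)\,\theta_{X,Ey_0}(x),
\end{equation}
and every such product occurs. Assertion (1) follows by interchanging the integrals over $[\rU(X)]$ and over the compact space $[H]$.

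For (2), let $X^+$ be the sum of $X$ and a hyperbolic plane. Since $\tau$ is generic at the split places, its lifts to spaces of dimension less than $m$ vanish \cite[Corollary~4.2]{FM}. In this situation the lift in equal rank can be non-zero only if the central value is non-zero \cite[Theorem~10.1]{Ya}. So the lift of $\tau$ to $\rU(X^+)$ is zero.

Realize the Weil representation for $(X^+,Y)$ on the mixed model $\mathcal S(Y(\mA))\otimes\omega_{X,Y}$. The centre of the Heisenberg subgroup of $\rU(X^+)$ acts through the norm form on $Y$. The vectors of norm $(y_0,y_0)$ form one $\mathbf G(F)$-orbit, with stabilizer $H(F)$. Hence, for the test vector $\phi_1\otimes\phi_2$, the corresponding Fourier coefficient of the lift of $\varphi$ at the identity is
\[
\int_{H(\mA)\backslash\mathbf G(\mA)}\phi_1(g^{-1}y_0)\int_{[H]}\theta^{\phi_2}_{X,Y}(1,hg)\,\overline{\varphi(hg)}\,dh\,dg .
\]
This vanishes for all $\phi_1$, and the orbit of $y_0$ is closed in $Y(\mA)$. So the inner integral vanishes at $g=1$ for all $\phi_2$. By \eqref{seesaw}, $\varphi|_{H(\mA)}$ lies in $\mathcal N$.
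\end{proof}

\subsection{The period}\label{ss:period}
At a split place we identify $\mathbf G$ with $\GL_m$ so that $H$ is the upper left block $\GL_{m-1}$. By Lemma~\ref{theta} and (R), there is a non-zero $\vartheta\in\Theta$ which is fixed by a hyperspecial subgroup above $p$, and on which the Iwahori subgroup at $v_0$ acts by the character $(\chi_0,\dots,\chi_0,1,1)$. We take $\vartheta$ to be a pure tensor. By weak approximation, after a translation away from $p$ and $v_0$ we may assume that $\vartheta(1)\ne0$.

Decompose the representation of $H(\mA)$ generated by $\vartheta|_{H(\mA)}$ into an orthogonal sum of irreducible ones. Let $f_\sigma\in\sigma$ be a non-zero component of $\vartheta|_{H(\mA)}$, and put
\[
\ell(\varphi)=\int_{[H]}\varphi(h)\overline{f_\sigma(h)}\,dh .
\]
Then $\ell(\vartheta)\ne0$. By Proposition~\ref{pullback}~(1), $\sigma$ is orthogonal to $\mathcal N$. Hence
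\begin{equation}\label{kills}
\ell\text{ vanishes on every $\tau$ as in Proposition~\ref{pullback}~(2).}
\end{equation}
Let $\rho_\sigma$ be the Galois representation attached to $\BC(\sigma)\otimes\mu^{-1}$. The Iwahori subgroup of $H$ at $v_0$ acts on $f_\sigma$ by $(\chi_0,\dots,\chi_0,1)$. So $\sigma_{v_0}$ is a subquotient of a principal series with these inertial characters, and
\begin{equation}\label{sigma g0}
\rho_\sigma(g_0)\text{ has the eigenvalues }\ii,\dots,\ii,1 .
\end{equation}

\section{Selmer groups and central values}\label{s:criterion}
\begin{theorem}\label{criterion}
Let $\Sigma$ be of separated type and let $p$ be good. Assume \textup{(R)} and \textup{(D)}. If $h(W)=h(W(-1))=0$, then $L(\frac12,\Sigma)\neq0$.
\end{theorem}

\subsection{A local identity}\label{ss:local}
In this subsection we work over a non-archimedean local field with ring of integers $\mathfrak o$, uniformizer $\varpi_0$ and residue field of order $q$. Let $K_0\subset\GL_m(\mathfrak o)$ consist of the matrices whose last row is $(0,\dots,0,*)$ modulo $\varpi_0$. Put
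\[
\mathsf U=\sum_{x\in(\mathfrak o/\varpi_0)^{m-1}}\begin{pmatrix}\varpi_01_{m-1}&x\\&1\end{pmatrix},
\qquad \mathsf X=q^{(m-2)/2}\,(\varpi_01_m)\,\mathsf U^{-1}.
\]
These operators act on the vectors fixed by $K_0$, and on those fixed by the kernel of $k\mapsto k_{mm}\bmod\varpi_0$ in $K_0$. Here $\mathsf U$ is the restriction of an invertible element of the Hecke algebra over $\mZ[1/q]$ of the pro-unipotent Iwahori subgroup.

Let $\mathsf T_j$ be the element of the spherical Hecke algebra of $\GL_{m-1}$ whose eigenvalue for the Satake parameter $(b_1,\dots,b_{m-1})$ is the coefficient $Q_j$ of $Z^j$ in
\[
Q(Z)=\prod_l(1-Z/b_l).
\]
The next lemma is a form of Reeder's description of oldforms \cite{Re}.

\begin{lemma}\label{local identity}
Let $\varphi$ be a spherical vector in an irreducible representation of $\GL_m$ with Satake parameter $(q^{1/2}\gamma_1,\dots,q^{1/2}\gamma_m)$. Put $C(Z)=\prod_i(Z-\gamma_i)$. Let $\ell$ be a linear form on the $\GL_{m-1}(\mathfrak o)$-fixed vectors such that $\ell\circ\mathsf T_j=Q_j\,\ell$ for all $j$, for some $(b_l)$. Then for every polynomial $P$,
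\[
\ell(P(\mathsf X)\varphi)=[PQ]\cdot\ell(\varphi),
\]
where $[R]$ is the constant term of the remainder of $R$ on division by $C$.
\end{lemma}
\begin{proof}
It suffices to prove that $P(\mathsf X)\varphi=\sum_j[PZ^j]\,\mathsf T_j\varphi$ for the spherical vector of every unramified principal series. Both sides depend polynomially on $\gamma_i^{\pm1}$, so we may take $\gamma$ in general position and work in the Whittaker model. There a $\GL_{m-1}(\mathfrak o)$-fixed vector is determined by its restriction to $\GL_{m-1}$. It is therefore determined by its Rankin--Selberg integrals $I_b$ against the spherical Whittaker functions with parameters $(b_l^{-1})$, for large $b_l$. We have $I_b\circ\mathsf T_j=Q_jI_b$.

Let $s_\nu$ denote the Schur polynomials, and let $\nu$ run over the partitions with at most $m-1$ parts. For the normalized $\varphi$ and $a\ge0$, Shintani's formula gives
\[
I_b(\mathsf U^a\varphi)=q^{a(m-1)}\sum_\nu s_{(\nu_1+a,\dots,\nu_{m-1}+a,0)}(\gamma)\,s_\nu(b^{-1}).
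\]
We have $s_{(\nu,0)}(\gamma)=\sum_is_\nu((\gamma_l)_{l\ne i})\prod_{l\neq i}(1-\gamma_i/\gamma_l)^{-1}$. With Cauchy's identity this yields
\[
\frac{I_b(\mathsf U^a\varphi)}{I_b(\varphi)}=\sum_i\Bigl(q^{m-1}\prod_{l\ne i}\gamma_l\Bigr)^a\frac{Q(\gamma_i)}{\prod_{l\neq i}(1-\gamma_i/\gamma_l)} .
\]
Since $\mathsf U$ is invertible on the finite-dimensional space of $K_0$-fixed vectors, the formula holds for all $a\in\mZ$. The element $\varpi_01_m$ acts by $q^{m/2}\prod_l\gamma_l$. Therefore
\[
\frac{I_b(P(\mathsf X)\varphi)}{I_b(\varphi)}=\sum_i\frac{P(\gamma_i)Q(\gamma_i)}{\prod_{l\neq i}(1-\gamma_i/\gamma_l)}=[PQ]
\]
by Lagrange interpolation. This proves the identity.
\end{proof}

\subsection{Forms of auxiliary level}
For an automorphic representation $\tau$ of $\mathbf G(\mA)$ with $\tau_\infty\simeq\Theta_\infty$, let $\rho_\tau$ be the semisimple Galois representation corresponding to $\BC(\tau)\otimes\mu^{-1}|\det|^{1/2}$. Thus
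\[
\rho_\Theta=W\oplus L\oplus L(1).
\]
Choose a neat level $K=\prod_vK_v$, hyperspecial above $p$, which fixes $\vartheta$. Let $S$ be a finite set containing the places above $p\infty$ and all places where $E$, $\mu$, $\Sigma$, $K$ or $K\cap H$ is ramified.

Fix a $K_p$-stable $\cO$-lattice in the algebraic representation dual to $\Theta_\infty$. For $K'\subset K$, let $\mathcal S(K')$ be the $\cO$-module of algebraic modular forms of level $K'$ with values in this lattice. Evaluation at the archimedean component of $\vartheta$ embeds $\mathcal S(K')\otimes\mC$ in the space of automorphic forms. After scaling and enlarging $L$, we have $\vartheta\in\mathcal S(K)$. On forms fixed by $K\cap H$, the period $\ell$ is a fixed finite linear combination of values at points of $H$. So we may scale $\ell$ once and for all so that $\ell(\mathcal S(K'))\subset\cO$ whenever $K\cap H\subset K'\subset K$.

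Let $k\geq1$. By Chebotarev's theorem, choose a prime $\fq$ of $E$ outside $S$ and split over $F$, whose Frobenius acts as $g_0$ on $\overline W$, on $\overline\rho_\sigma$ and on the $p^k$-th roots of unity. Below, \emph{bounded} means bounded independently of $k$ and $\fq$. The field $L$ does not depend on them.

Let $\Delta$ be the quotient of order $p^k$ of $(\cO_E/\fq)^\times$. Let $K_0(\fq)\subset K$ have the component $K_0$ at $\fq$, and let $K_1(\fq)$ be the kernel of the map $K_0(\fq)\to\Delta$ given by the last diagonal entry. Since $K$ is neat, $\mathcal S(K_1(\fq))$ is free over $\cO[\Delta]$.

Let $\mathscr T$ be the finite set of $\tau$ which contribute to $\mathcal S(K_1(\fq))$ and satisfy $\overline\rho_\tau\simeq\overline\rho_\Theta$. Put $\rho=(\rho_\tau)_{\tau\in\mathscr T}$. Let $\mT\subset\prod_{\mathscr T}\overline{\mQ}_p$ be the $\cO$-algebra generated by the traces of $\rho$. It is a local factor of the Hecke algebra generated at the unramified split places. Let $\mathcal M$ be the corresponding direct summand of $\mathcal S(K_1(\fq))$. Let $\lambda\colon\mT\to\cO$ be the projection to $\Theta$, with kernel $\mathfrak p$.

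We apply Section~\ref{ss:local} at $\fq$, to the action of $\GL_m(E_\fq)$ twisted by $\mu_\fq^{-1}\circ\det$. The operator $\mathsf X$ preserves $\mathcal M$, because its normalizing constant is a value of the algebraic Hecke character $\mu^{-1}|\cdot|^{-N/2}$ and so lies in $\cO^\times$. It commutes with $\mT$ and $\Delta$. Choose $P\in\cO[Z]$ with $P(1)\equiv1\bmod\varpi$ such that $P(\mathsf X)$ projects $\mathcal M$ onto the summand where $\mathsf X-1$ is topologically nilpotent.

\begin{lemma}\label{unit}
We have $\ell(P(\mathsf X)\vartheta)\in\cO^\times\ell(\vartheta)$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{local identity}. The $\gamma_i$ and the $b_l$ are the Frobenius eigenvalues of $\rho_\Theta$ and $\rho_\sigma$ at $\fq$. By \eqref{sigma g0} and the choice of $\fq$,
\[
C\equiv(Z-\ii)^N(Z-1)^2,\qquad Q\equiv(1-Z/\ii)^N(1-Z)\pmod\varpi .
\]
Hence $PQ\equiv P(1)Q$ modulo $(\varpi,C)$, and $[PQ]\equiv1$.
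\end{proof}

\subsection{Reducibility of the congruent Galois representations}
From now on assume that $h(W)=h(W(-1))=0$. The next lemma is a uniform version of Ribet's lemma. Compare \cite[Chapter~1]{BC1}, and \cite{NT} for estimates of this kind.

\begin{lemma}\label{ribet}
There is $t_1\in\mT$, with $\lambda(t_1)$ non-zero of bounded valuation, which has the following property. If $\tau\in\mathscr T$ and $t_1(\tau)\neq0$, then $\rho_\tau=A\oplus B$ with $\overline A\simeq\overline W$.
\end{lemma}
\begin{proof}
Let $\cR\subset\prod_\tau\End(\rho_\tau)$ be the $\mT$-algebra generated by $\rho(G_E)$. It is finite and flat over $\cO$. Let $T\subset W$ be a lattice. The three constituents of $\overline\rho_\Theta$ are distinct and absolutely irreducible. So the projection to $\Theta$ maps $\cR$ onto $\End(T)\times\cO\times\cO$. Let $\fJ$ be the kernel.

The element $\rho(g_0)$ has $2$-power order, so it is semisimple with eigenvalues $\ii$ and $1$. Thus
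\[
\varepsilon=(\rho(g_0)-1)/(\ii-1),\qquad\varepsilon'=1-\varepsilon
\]
are idempotents of $\cR$. Write $\varepsilon'=\varepsilon_0+\varepsilon_1$, with orthogonal idempotents $\varepsilon_j$ lifting the projectors to $L(j)$. Put $\mathcal B=\varepsilon\cR\varepsilon'=\varepsilon\fJ\varepsilon'$. We shall find $t_1$ which annihilates $\mathcal B$. If $t_1(\tau)\neq0$, the image of $\varepsilon'$ in $\rho_\tau$ is then $G_E$-stable, and the lemma follows because $\rho_\tau$ is semisimple.

\emph{Step 1: a bounded power of $p$ kills $\varepsilon(\fJ/\fJ^2)\varepsilon'$.}
Write the $\End(T)$-module $\varepsilon(\fJ/\fJ^2)\varepsilon_j$ as $T\otimes_\cO M_j$. The $\cR$-module $\cR\varepsilon_j/(\fJ^2\varepsilon_j+\varepsilon'\fJ\varepsilon_j)$ is an extension of $\cO(j)$ by $T\otimes M_j$. Pushing it out along $\phi\colon M_j\to L/\cO$ gives an extension $\mathcal E_\phi$ of $\cO(j)$ by $T\otimes\phi(M_j)$. We obtain a linear map
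\begin{equation}\label{ext}
\Hom_\cO(M_j,L/\cO)\longrightarrow H^1\bigl(E,(W/T)(-j)\bigr).
\end{equation}

This map is injective. Indeed $H^0(E,\overline W(-j))=0$, so $\mathcal E_\phi$ splits over $G_E$ if its class vanishes. Then $\varepsilon'\mathcal E_\phi$, the submodule fixed by $g_0$, is stable under $G_E$ and $\mT$. It contains the generator $\varepsilon_j$ of $\mathcal E_\phi$, so $\phi=0$.

The classes in the image of \eqref{ext} are unramified outside $S$ and $\fq\bar\fq$. They vanish at $\fq$ and $\bar\fq$, because Frobenius acts there on $\overline W(-j)$ by $\pm\ii$ and the norm of $\fq$ is $1$ modulo $p$. Above $p$, the module $\mathcal E_\phi$ is a quotient of the crystalline lattice $\cR$, so the classes lie in $H^1_f$ by (FL). By Lemma~\ref{selmer basic} and the assumption $h(W(-j))=0$, the classes with these properties form a finite group. It does not depend on $\fq$, and Step 1 follows.

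\emph{Step 2: $p^C\mathcal B\subset\mathfrak p\mathcal B$ for a bounded $C$.}
Since $p>m$, the characteristic polynomial of $x\in\cR$ has coefficients in $\mT$. If $x\in\fJ$, it is congruent to $Z^m$ modulo $\mathfrak p$, so $x^m\in\mathfrak p\cR$. As $m!$ is invertible, the Nagata--Higman theorem \cite{Hi} gives
\begin{equation}\label{nil}
\fJ^{2^m}\subset\mathfrak p\cR .
\end{equation}
Insert $1=\varepsilon+\varepsilon'$ between the factors of a product in $\varepsilon\fJ^a\varepsilon'$. Every resulting term has a factor in $\varepsilon\fJ\varepsilon'$. So the power of $p$ from Step 1 maps $\varepsilon\fJ^a\varepsilon'$ into $\varepsilon\fJ^{a+1}\varepsilon'$. Now use \eqref{nil}.

\emph{Step 3: $\mathcal B$ has a bounded number of generators over $\mT$.}
Let $\overline\cR$ be the quotient of $\cR$ by the maximal ideal of $\mT$. It is spanned by the image of $G_E$. By \eqref{nil}, the image $\overline\fJ$ of $\fJ$ is its radical and $\overline\fJ^{2^m}=0$. Let $\Gamma_\fq$ be the Galois group of the maximal extension of $E$ unramified outside $S$ and $\fq\bar\fq$. Then
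\[
\dim\overline\fJ/\overline\fJ^2\le m^2\dim\mathrm{Ext}^1_{\overline\cR}(\overline\rho_\Theta,\overline\rho_\Theta)\le m^2\dim H^1(\Gamma_\fq,\End\overline\rho_\Theta).
\]
Allowing ramification at $\fq\bar\fq$ raises the dimension of the last group by at most $2m^2$. So $\dim\overline\cR$ is bounded, and Nakayama's lemma applies.

Choose $d$ generators of $\mathcal B$, with $d$ bounded. By Step 2, $p^C$ acts on them through a matrix $\Phi$ with entries in $\mathfrak p$. Then $t_1=\det(p^C-\Phi)$ kills $\mathcal B$, and $\lambda(t_1)=p^{Cd}$.
\end{proof}

\begin{lemma}\label{endoscopic}
There is $t\in\mT$, with $\lambda(t)$ non-zero of bounded valuation, which has the following property. Suppose that $\tau$ contributes to $tP(\mathsf X)\mathcal M$ with a non-trivial character of $\Delta$. Then the parameter of $\tau$ is generic, and $\Sigma$ is an isobaric summand of $\BC(\tau)\otimes\mu^{-1}$.
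\end{lemma}
\begin{proof}
Consider the lifts of $\overline W$ which are unramified outside $S$. Their Swan conductors away from $p$ are those of $\overline W$. So by (L1) they come from cusp forms of bounded conductor and fixed infinity type, and they are finite in number. We may assume that their traces lie in $L$. For each such lift $A'\not\simeq W$, choose $g_{A'}\in G_E$ with $\tr A'(g_{A'})\ne\tr W(g_{A'})$. Put
\[
t=t_1\prod_{A'}\bigl(\tr(\varepsilon\rho(g_{A'}))-\tr A'(g_{A'})\bigr).
\]
Then $\lambda(t)$ is non-zero of bounded valuation.

Let $\tau$ be as in the statement, and write $\rho_\tau=A\oplus B$ by Lemma~\ref{ribet}. The component of $\tau$ at $\fq$ is induced from a spherical representation of $\GL_{m-1}$ and a ramified character (cf.\ \cite[Lemma~3.1.6]{CHT}). So $\rho_\tau$ at $\fq$ is the sum of an unramified representation and one ramified character $\xi$. Passing to the Jacquet module, we see that $\mathsf X$ acts on the $K_1(\fq)$-fixed vectors by $\xi(\varpi_0)$. By the choice of $P$, this number reduces to $1$, whereas Frobenius acts on $\overline A$ by $\ii$. Hence $\xi$ occurs in $B$, and $A$ is unramified at $\fq$.

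The constituent $A$ is the only one with reduction $\overline W$, so $A^c\simeq A^*$. The corresponding form is symmetric because its reduction is. Thus $A$ is a lift, and it is unramified outside $S$. Since $t(\tau)\neq0$, we get $A\simeq W$.

The element $g_0$ acts trivially on $B$, so the eigenvalue $\ii$ of $\rho_\tau(g_0)$ has multiplicity $N$. Hence $W$ occurs in a summand $\tau_1[1]$ of the parameter twisted by $\mu^{-1}$, and $W_{\tau_1}=W\oplus B_1$ with $B_1\subset B$. We claim that $B_1=0$.

If $\dim B_1=1$, then $B_1$ comes from a Hecke character, and this contradicts the cuspidality of $\tau_1$ \cite{JS}. If $\dim B_1=2$, we use an argument of Ramakrishnan~\cite{Ra}. Let $\nu$ be the unitary Hecke character attached to $\det B_1$. The identity
\[
\wedge^2W_{\tau_1}\oplus\mathrm{Sym}^2W=(W_{\tau_1}\otimes W)\oplus\det B_1
\]
gives, for partial $L$-functions,
\[
L(s,\tau_1,\wedge^2\otimes\nu^{-1})\,L(s,\Sigma,\mathrm{Sym}^2\otimes\nu^{-1})=L(s,\tau_1\times\Sigma\otimes\nu^{-1})\,\zeta_E(s).
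\]
The right-hand side has a pole at $s=1$. Twisted symmetric and exterior square $L$-functions do not vanish at $s=1$ \cite{Sh}. So $L(s,\tau_1\times\tau_1\otimes\nu^{-1})$ or $L(s,\Sigma\times\Sigma\otimes\nu^{-1})$ has a pole there. This means that $\tau_1\simeq\tau_1^\vee\otimes\nu$ or $\Sigma\simeq\Sigma^\vee\otimes\nu$. Both are impossible, since $\det B_1(g_0)=1$ and $g_0$ has the eigenvalue $\ii$ but not $-\ii$ on $W_{\tau_1}$ and on $W$.

Thus $\tau_1=\Sigma$. The rest of the parameter has rank two. It is not of the form $\nu'[2]$, since exactly one character in $B$ is ramified at $\fq$. So the parameter is generic.
\end{proof}

\subsection{Proof of Theorem~\ref{criterion}}
Suppose that $L(\frac12,\Sigma)=0$. The module $\mathcal M$ is free over $\cO[\Delta]$, and $\vartheta$ is $\Delta$-invariant. So $\vartheta=\sum_{\delta\in\Delta}\delta f$ for some $f\in\mathcal M$. Decompose $f'=tP(\mathsf X)f$ over $\overline{\mQ}_p$ into eigenvectors $f'_\omega$ for the characters $\omega$ of $\Delta$.

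Let $\omega\neq1$. By Lemma~\ref{endoscopic}, every $\tau$ contributing to $f'_\omega$ has a generic parameter and satisfies $L(\frac12,\BC(\tau)\otimes\mu^{-1})=0$. Hence $\ell(f'_\omega)=0$ by \eqref{kills}. It follows that
\[
p^{-k}\lambda(t)\,\ell(P(\mathsf X)\vartheta)=\ell(f'_1)=\ell(f')\in\cO .
\]
By Lemmas~\ref{unit} and~\ref{endoscopic}, the number $\lambda(t)\ell(P(\mathsf X)\vartheta)$ is non-zero of bounded valuation. This is a contradiction for large $k$. \qed

\section{Selmer groups of twists}\label{s:twist}
\begin{proposition}\label{twist}
Let $\Sigma_1,\dots,\Sigma_t$ be of separated type, with a common good prime $p$. Assume that they satisfy \textup{(R)} with the same $w_0$ and $\chi_0$. For every finite set $S$ there is $\chi\in\cX_S$ of $p$-power order such that, for all $j$,
\[
h(W_{\Sigma_j}\otimes\chi)\le1,\qquad h(W_{\Sigma_j}(-1)\otimes\chi)=0 .
\]
\end{proposition}

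\subsection{First reductions}
We may assume that $S$ contains $v_0$ and the places above $p$. Put $\mathbf U=\bigoplus_j\bigl(W_{\Sigma_j}\oplus W_{\Sigma_j}(-1)\bigr)$. Replace $\mathbf U$ by a twist which minimizes $h(\mathbf U\otimes\chi)$ among the $\chi\in\cX_S$ of $p$-power order. Then enlarge $S$ so that it is large and $\mathbf U$ is unramified outside it. With $r=h(\mathbf U)$, we have
\begin{equation}\label{minimal}
h(\mathbf U\otimes\chi)\geq r\quad\text{for all $\chi\in\cX_S$ of $p$-power order.}
\end{equation}
We shall show that the conclusion holds with $\chi=1$. Let $\mathbf T\subset\mathbf U$ be a direct sum of lattices, and put $\mathbf A=\mathbf U/\mathbf T$.

Call $\fq$ a \emph{$k$-prime} if it is as in Lemma~\ref{characters}~(1) with $d=p^k$, and Frobenius acts on $\mathbf T/p^k$ by $\ii$ at $\fq$ and by $-\ii$ at $\bar\fq$. Then
\begin{equation}\label{local zero}
H^1(E_w,\mathbf T/p^k)=H^1(E_w,\mathbf A)=0\qquad(w=\fq,\bar\fq).
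\end{equation}
Let $\kappa$ be given by that lemma. Let $E_\kappa/E$ be the extension which it cuts out, with Galois group $\Delta$. All places above $S$ split completely in $E_\kappa$.

\subsection{Selmer classes are norms}
\begin{lemma}\label{norms}
There is a constant $C$, independent of $k$ and $\fq$, such that $p^CH^1_f(E,\mathbf T)$ lies in the image of the corestriction from $H^1_f(E_\kappa,\mathbf T)$.
\end{lemma}
\begin{proof}
Put $\mathcal H=H^1_f(E_\kappa,\mathbf T)$, $R=\cO[\Delta]$ and $M=\Hom_\cO(\mathcal H,\cO)$. Since $g_0\in G_{E_\kappa}$, we have $H^0(E_\kappa,\mathbf A)=0$. So $\mathcal H$ is torsion-free, and restriction identifies $H^1(E,\mathbf A)$ with $H^1(E_\kappa,\mathbf A)^\Delta$. By \eqref{local zero} and the splitting at $S$, this gives an injection
\[
(\mathcal H\otimes L/\cO)^\Delta\hookrightarrow H^1_f(E,\mathbf A).
\]
Both sides have corank $r$, and the left one is dual to $M_\Delta$. Hence $M_\Delta$ has rank $r$, and the length of its torsion is at most a constant $C$.

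Choose a presentation matrix $\Phi$ of the $R$-module $M$, with $d$ generators. Some minor $\delta$ of size $d-r$ has an augmentation $\delta_0\in\cO$ dividing $p^C$. By \eqref{minimal}, $\Phi$ has rank at most $d-r$ at every character of $\Delta$. So all its minors of size $d-r+1$ vanish in $R$.

Consider the $r$ generators not involved in $\delta$. By Cramer's rule, for each of them there is a homomorphism $M\to R$ which takes the value $\delta$ on it and $0$ on the other $r-1$. These generators form a basis of $M_\Delta\otimes L$. Therefore the image of the augmentation map $\Hom_R(M,R)\to\Hom_\cO(M_\Delta,\cO)$ contains $\delta_0\Hom_\cO(M_\Delta,\cO)$. This map is the norm map $\mathcal H\to\mathcal H^\Delta$. Since $H^1_f(E,\mathbf T)$ injects into $\mathcal H^\Delta$, the lemma follows.
\end{proof}

\subsection{Proof of Proposition~\ref{twist}}
Suppose that the conclusion fails for a summand $U$ of $\mathbf U$, with lattice $T$. By Lemma~\ref{selmer basic}, there are non-torsion classes
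\[
x\in H^1_f(E,T),\qquad y\in H^1_f(E,T^*).
\]
If $U=W_{\Sigma_j}$, then $U^{*c}\simeq U$ and $h(U)\geq2$. In this case we choose the classes so that $x$ and the conjugate $y^c$ are linearly independent. If $U=W_{\Sigma_j}(-1)$, then $U^{*c}\not\simeq U$.

Let $\Gamma$ be the Galois group of the maximal extension of $E$ unramified outside $S$. Represent $x$ and $y$ by cocycles on $\Gamma$. The class $x\cup y\in H^2(\Gamma,\cO(1))$ has trivial local invariants, so it is torsion. After scaling $x$ we may write $x\cup y=db$, with a continuous cochain $b\colon\Gamma\to\cO(1)$. For $g\in\Gamma$ acting on $U$ by $\pm\ii$, put
\[
\beta(g)=b(g)-\bigl\langle(g-1)^{-1}x(g),\,y(g)\bigr\rangle .
\]
Let $\Gamma_0$ be the kernel of the action of $\Gamma$ on $\mathbf U\oplus\mathbf U^c\oplus L(1)$. Let $\gamma=[h,h']$ with $h,h'\in\Gamma_0$, and put $g=\gamma g_0$. We claim that
\begin{equation}\label{reciprocity}
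\beta(g)+\beta(g^c)=0 .
\end{equation}

The field generated by all $p$-power roots of the elements of $\cO_{E,S}^\times$ is an abelian pro-$p$ extension of $E(\zeta_{p^\infty})$. Both $\gamma$ and $g_0$ act trivially on it. So for every $k$, Chebotarev's theorem gives a $k$-prime $\fq$ with the following property: modulo $p^k$, the cochains $x,y,b$ take the same values at Frobenius elements of $\fq$ and $\bar\fq$ as at $g$ and $g^c$.

By Lemma~\ref{norms} and Shapiro's lemma, $p^Cx$ lifts to a Selmer class with coefficients in $T\otimes\cO[\Delta]$. Apply the ring homomorphism
\[
\cO[\Delta]\to(\cO/p^k)[Z]/(Z^2),\qquad\delta\mapsto1+\kappa(\delta)Z.
\]
We get a cocycle $p^Cx+x'Z$, where $x'$ takes values in $T/p^k$ and satisfies $dx'=-p^C\kappa\cup x$. Hence
\[
z=x'\cup y-p^C\kappa\cup b
\]
is a $2$-cocycle with values in $(\cO/p^k)(1)$. We compute its local invariants.

Outside $S$ and $\fq\bar\fq$, the cocycle $z$ is unramified, so its invariant is zero. At $w$ above $S$, the character $\kappa$ is trivial and $x'$ is a cocycle coming from $H^1_f(E_w,T)$. It pairs to zero with $y$.

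At $w=\fq$ or $\bar\fq$, write $x=du$ with $u\in T/p^k$. Then $x'-p^C\kappa\cup u$ is a cocycle, and it is a coboundary by \eqref{local zero}. So $z$ is cohomologous at $w$ to $-p^C\kappa\cup(b-u\cup y)$. The unramified cocycle $b-u\cup y$ takes the value $\beta(g)$ at the Frobenius of $\fq$, and $\beta(g^c)$ at that of $\bar\fq$. Since $\kappa$ is totally ramified at $w$, the invariant of its cup product with an unramified cocycle is obtained from the value at Frobenius by an isomorphism $(\cO/p^k)(1)\to\cO/p^k$. This isomorphism is the same for $\fq$ and $\bar\fq$, because $c$ acts by $-1$ both on $\kappa$ and on $\cO(1)$.

The invariants of $z$ add up to zero. Hence $p^C(\beta(g)+\beta(g^c))\equiv0\bmod p^k$ for all $k$, which proves \eqref{reciprocity}.

We have $x(\gamma)=y(\gamma)=0$, so $\beta(\gamma g_0)=\beta(g_0)+b(\gamma)$, and similarly for the conjugates. Comparing \eqref{reciprocity} for $\gamma g_0$ and for $g_0$ gives $b(\gamma)+b(\gamma^c)=0$. The equation $db=x\cup y$ gives
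\[
b([h,h'])=\langle x(h'),y(h)\rangle-\langle x(h),y(h')\rangle .
\]
Thus the image of the $\Gamma$-equivariant homomorphism
\[
\Gamma_0\to U\oplus U^*\oplus U^c\oplus U^{*c},\qquad h\mapsto\bigl(x(h),y(h),x(h^c),y(h^c)\bigr)
\]
is isotropic for a non-zero alternating form. In particular it does not span the target.

On the other hand, $g_0$ is central in $\Gamma/\Gamma_0$ and acts on the four summands by $\ii,-\ii,-\ii,\ii$. So restriction to $\Gamma_0$ is injective on the first cohomology of each summand. The summands are absolutely irreducible. The only possible isomorphisms among them are $U\simeq U^{*c}$ and its conjugate, and in that case the classes concerned are linearly independent. By Schur's lemma the image spans the target. This contradiction proves the proposition. \qed

\section{Proof of Theorem~\ref{nonvanishing}}\label{s:nonvanishing}
\subsection{The parity of the Selmer rank}
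For $\Sigma$ of separated type and a good prime $p$, put
\[
\partial(\Sigma)=\epsilon(\Sigma)\,(-1)^{h(W_\Sigma)}.
\]

\begin{lemma}\label{congruence}
If $W_{\Sigma'}$ is a lift of $\overline W_\Sigma$, then $\partial(\Sigma')=\partial(\Sigma)$.
\end{lemma}
\begin{proof}
Let $\mathcal V$ and $\mathcal V'$ be the representations of $G_F$ induced from $W_\Sigma$ and $W_{\Sigma'}$. Induction preserves Selmer groups and global root numbers. Since the polarizations are symmetric, $\mathcal V$ and $\mathcal V'$ carry alternating pairings with values in $L(1)$. Since $\overline W_\Sigma$ is absolutely irreducible, we may scale the pairings so that the induced lattices are self-dual, with isometric reductions.

For a finite place $v$ of $F$, let $\mathcal F_v$ and $\mathcal F'_v$ be the images of the two groups $H^1_f$ in the local cohomology of the common reduction. Put $\delta_v=\dim\mathcal F_v/(\mathcal F_v\cap\mathcal F_v')$. The formula of Mazur and Rubin~\cite{MR1}, in the form given in \cite{Ne}, is
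\[
h(W_\Sigma)-h(W_{\Sigma'})\equiv\sum_v\delta_v\pmod2 .
\]
For $v\nmid p$, Nekov\'a\v r~\cite[Theorem~2.17]{Ne} proves that $(-1)^{\delta_v}$ is the ratio of the local root numbers of $\mathcal V$ and $\mathcal V'$. Both statements contain correction terms given by the invariants of $\mathcal V$ and $\mathcal V'$, which vanish here by purity.

For $v\mid p$, we have $\delta_v=0$ by (FL), and both local root numbers are $1$. At infinity the root numbers agree because the weights agree. The lemma follows.
\end{proof}

\begin{proposition}\label{parity}
If $\Sigma$ satisfies \textup{(R)}, then $\partial(\Sigma)=1$.
\end{proposition}
\begin{proof}
We first construct a lift with root number $-1$ which satisfies (R) and (D). Choose a place $q$ of $F$, unramified for all data, whose Frobenius is complex conjugation in the field cut out by $\overline W$ and $\zeta_p$ over $E$. Then $q$ is inert in $E$, its norm is $-1$ modulo $p$, and $G_{E_q}$ acts trivially on $\overline W$. Let $\chi_q$ be a character of $E_q^\times/F_q^\times$ of order $p$. It is tamely ramified.

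Diagonalizing the symmetric form, we write $\overline W$ at $q$ as an orthogonal sum of $N$ unramified polarized characters. Lift each of them to an unramified polarized character, and twist the first by $\chi_q$. By (L2) and (L1), there is a lift $W_{\Sigma'}$ whose inertial type at $q$ is $\chi_q\oplus\mathbf 1^{N-1}$, and $\Sigma'$ satisfies (R). The ramified character in the parameter at $q$ is conjugate self-dual of multiplicity one, hence conjugate symplectic. So $\Sigma'$ satisfies (D).

By Lemma~\ref{characters}~(2), there is an anticyclotomic character $\xi$ which equals $\chi_q$ at $q$, is trivial at the other non-split places, and is unramified above $p$ and $v_0$. It has finite order, and we may replace it by its $p$-part. The representations $\Sigma'\otimes\xi^{-1}$ and $\Sigma'\otimes\xi$ have conductor exponents $N-1$ and $N$ at $q$. They agree at the other non-split places. By Section~\ref{ss:root}, one of them has root number $-1$. Call it $\Sigma''$.

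By Proposition~\ref{twist}, after a further twist of $p$-power order we may assume that $h(W_{\Sigma''})\le1$ and $h(W_{\Sigma''}(-1))=0$. The root number forces $L(\frac12,\Sigma'')=0$. So Theorem~\ref{criterion} gives $h(W_{\Sigma''})=1$, that is, $\partial(\Sigma'')=1$. Lemma~\ref{congruence} completes the proof.
\end{proof}

\subsection{End of the proof}
We may assume that $S$ is large and contains the places above $2$ and those where some $\Sigma_j$ ramifies. By Lemma~\ref{characters}~(1) with $d=4$, there is $\chi_0\in\cX_S$ which has order $4$ on inertia at a split place $w_0$ outside $S$. Replace each $\Sigma_j$ by $\Sigma_j\otimes\chi_0$, so that (R) holds. Choose a common good prime $p$ by Lemma~\ref{good}. Add $v_0$ and the places above $p$ to $S$.

To arrange (D), we make a quadratic base change. Choose a prime number $D$ which splits completely in $E$ and is a square unit at every rational prime below $S$. Put $F'=F(\sqrt D)$ and $E'=E(\sqrt D)$. The quadratic character $\eta$ of $E'/E$ lies in $\cX_S$. Apply Proposition~\ref{twist} to the representations $\Sigma_j$ and $\Sigma_j\otimes\eta$, after adding the places above $D$ to $S$. Let $\chi$ be the resulting character.

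All the $\Sigma_j\otimes\chi$ and $\Sigma_j\otimes\eta\chi$ have root number $1$. By Proposition~\ref{parity}, their Selmer ranks are even, hence zero. By Shapiro's lemma,
\[
H^1_f(E',W_{\Sigma_j}\otimes\chi)=H^1_f(E',W_{\Sigma_j}(-1)\otimes\chi)=0 .
\]

Let $\Sigma_j'$ be the base change of $\Sigma_j\otimes\chi$ to $E'$. The extension $E'/E$ ramifies above $D$, while $\Sigma_j\otimes\chi$ does not. So $\Sigma'_j$ is cuspidal, and $p$ remains good. Condition (R) holds since $v_0$ splits in $F'$. Condition (D) is automatic in odd rank, and in even rank it holds because each $r_v$ now occurs twice. Theorem~\ref{criterion} for $E'/F'$ gives
\[
L(\tfrac12,\Sigma_j\otimes\chi)\,L(\tfrac12,\Sigma_j\otimes\eta\chi)=L(\tfrac12,\Sigma_j')\neq0
\]
for every $j$.

Thus $\chi_0\chi$ has the required property for the original representations. It is ramified at $w_0$. Repeating the argument with $S$ enlarged by the ramification of the characters already found, we get infinitely many such characters. \qed

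\section{Proof of Theorem~\ref{main} and the corollaries}\label{s:main}
We use the local Gan--Gross--Prasad conjecture for tempered representations, proved by Beuzart-Plessis~\cite{BP} at finite places and by Xue~\cite{Xue} at real places. At a non-split place $v$, it says that \eqref{local} holds exactly when the character of the component group attached to $\pi_v$ is the one given by the root numbers of the summands of the parameter twisted by $\Lambda_v$, with the normalization of \cite[Section~17]{GGP}.

\subsection{Proof of Theorem~\ref{main}}
Clearly (c) implies (b). Also (b) implies (a), because the characters in $\cX$ are trivial at the non-split places.

Assume (a). By the multiplicity formula, the product of the local characters attached to $\pi$ is trivial on the element of the global component group defined by $\Pi_j$. By the local conjecture, this value is $\epsilon(\Pi_j\otimes\Lambda)$; see \cite[Section~26]{GGP}. So every $\Pi_j\otimes\Lambda$ has root number $1$, and it is of separated type. By Theorem~\ref{nonvanishing}, $L(\frac12,\pi\times\Lambda\chi)\neq0$ for infinitely many $\chi\in\cX_S$.

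Fix such a $\chi$. Condition \eqref{local} for $\Lambda\chi$ holds at the non-split places by (a). By (I), some representation nearly equivalent to $\pi$ has a Bessel period with respect to $\Lambda\chi$. It has the same components as $\pi$ at the split places, where all Bessel data are conjugate. So \eqref{local} holds there as well. Now (II) gives (c). \qed

\subsection{Proof of Corollary~\ref{existence}}
Fix a Hecke character $\mu$ with $\mu|_{\mA^\times}=\chi_E$. Let $\Sigma_j$, of rank $N_j$, be the cuspidal summands of $\BC(\pi)\otimes\mu^N$. They are conjugate symplectic. By Theorem~\ref{nonvanishing}, it suffices to find an anticyclotomic $\Lambda$ such that all $\Sigma_j\otimes\Lambda$ are of separated type with root number $1$.

By Lemma~\ref{characters}~(2), we may prescribe $\Lambda_v$ at the non-split places. We do this so that, for all $j$ and $v$,
\begin{equation}\label{stable}
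\epsilon_v(\Sigma_j\otimes\Lambda)=\epsilon_v(\mu\Lambda)^{N_j}.
\end{equation}
At an inert place where all data are unramified, take $\Lambda_v=1$. At an archimedean place, take $\Lambda_v=(z/\bar z)^{k_v}$ with $|k_v|$ large. This also makes the twists of separated type.

At the remaining non-split places, take $\Lambda_v$ highly ramified. By Deligne's stability theorem \cite{De}, the ratio of the two sides of \eqref{stable} is the value of $\omega_{\Sigma_j}^{-1}\mu^{N_j}$ at an element $y\in E_v^\times$. Here $\omega_{\Sigma_j}$ is the central character, and $y$ describes $\Lambda_v$ near $1$ in terms of the additive character. Since $\Lambda_v$ is trivial on $F_v^\times$ and the additive character is trivial on $F_v$, the quotient $\bar y/y$ is as close to $1$ as we wish. So we may replace $y$ by $(y+\bar y)/2\in F_v^\times$, where $\omega_{\Sigma_j}^{-1}\mu^{N_j}$ is trivial. This gives \eqref{stable}.

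Hence $\epsilon(\Sigma_j\otimes\Lambda)=\epsilon(\mu\Lambda)^{N_j}$. Changing the sign of one $k_v$ if necessary, we get $\epsilon(\mu\Lambda)=1$. \qed

\subsection{Proof of Corollary~\ref{hasse}}
The local conditions are clearly necessary. Suppose that they hold. At a non-split place the group $D_e(F_v)$ is compact, so \eqref{local} holds for some character $\Lambda_v$. At almost all such places we may take $\Lambda_v=1$, by the unramified computation in \cite[Theorem~2.2]{Liu}.

Let $v$ be archimedean. By the local conjecture, \eqref{local} depends only on the signs of the exponents of $\Pi_v\otimes\Lambda_v$. If $\pi_v$ is generic, these signs are all equal, and we may move $\Lambda_v$ further in the same direction. If the exponents of $\Pi$ differ by at least $3$, there is room to avoid $\pm\frac12$ without changing any sign. So in both cases we may assume that no exponent is $\pm\frac12$.

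By Lemma~\ref{characters}~(2), there is an anticyclotomic $\Lambda$ with these components, and it is separated from $\pi$. By Theorem~\ref{main}, $\pi$ has the $(e,\psi,\Lambda\chi)$-Bessel period for some $\chi$. In particular the inner integral over $[N_G]$ is not identically zero. \qed

\end{document}
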